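\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\FF}{\mathcal F}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Qi}{\mathcal Q_{\rm in}}
\newcommand{\Qo}{\mathcal Q_{\rm out}}
\newcommand{\qc}{q_{\rm crit}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{{\rm\theenumi}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

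\title{Stripe formation in a diffuse interface model for biomembranes:\\
the ground states of the Swift--Hohenberg energy\\ for all parameters and in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Swift--Hohenberg energy $\int(\Delta u)^2-q|\nabla u|^2+(u^2-\rho)^2$ is the local form of a model for pattern formation on biomembranes. We prove that its ground state energy per volume equals the one--dimensional one, for all $q,\rho\in\R$ and in every dimension. The periodic ground states are constants below a critical value of $q$ and straight stripes with a unique profile above it. For a double well potential, both occur at the critical value. As consequences we obtain the optimal constant in the periodic nonlinear interpolation inequality for second order phase transitions, and the asymptotics of the critical parameter of the non--local membrane model for shallow wells. The proof is by calibration and involves no small parameter.
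\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the minimisers of the energies
\begin{equation}\label{eq:energy}
F_{q,\eps}[u]:=\int_{\T^n}\frac1\eps W(u)-q\eps|\nabla u|^2+\eps^3(\Delta u)^2\ dx ,
\end{equation}
where $\T^n=\R^n/\Z^n$ and $W$ is an even quartic potential. The main example is the double well $W(s)=(s^2-1)^2$. The functional describes a two--component membrane whose composition $u$ is coupled to its curvature \cite{LA,SA,CDFL}. It is also the energy of the Swift--Hohenberg equation \cite{SH}, the standard model of isotropic pattern formation. One expects uniform phases for small $q$ and stripes with a period of order $\eps$ for large $q$.

\medskip

The energy \eqref{eq:energy} is the long wave approximation of
\begin{equation}\label{eq:nonlocal}
\FF_{q,\eps}[u]=\frac1\eps\int_{\T^n}W(u)+(1-q)\eps^2|\nabla u|^2-u^2+u(\mathbf 1-\eps^2\Delta)^{-1}u\ dx ,
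\end{equation}
which was used in \cite{KSA} to explain the formation of lipid rafts. For double well potentials and small $q>0$, energies of both types $\Gamma$--converge to a multiple of the perimeter, so that no fine patterns form \cite{CDFL,CSZ,FHLZ}. Brazke, Kn\"upfer and Marciniak--Czochra \cite{BKM} found the exact critical parameter for a sharp interface version of \eqref{eq:nonlocal}, and conjectured that fine scale patterns appear at this value. They also observed that their formula cannot give the critical parameter of the diffuse model. What is known about the latter rests on a nonlinear interpolation inequality from \cite{CDFL,CSZ}, whose constant is not identified there. This inequality states that \eqref{eq:energy} is non--negative for small $q$.

\medskip

For the diffuse energy \eqref{eq:energy}, we determine both where patterns begin and what they are. The critical parameter is the same in all dimensions. From this value on, the lowest possible energy per volume is that of periodic stripes, and no other non--constant periodic function attains it. In particular, hexagonal arrays, labyrinths and bicontinuous structures always have larger energy.

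\medskip

The key point is an identity which writes the excess of the energy over its one--dimensional infimum as a sum of non--negative terms (Lemma \ref{lem:identity}). It is built from a family of solutions of the one--dimensional Euler--Lagrange equation. We need no approximation of the optimal profile, and this is why the argument covers all parameters.

\paragraph{Related literature}
In one dimension, \eqref{eq:energy} is the energy of a second order material. The existence of periodic ground states and the transition between uniform and periodic phases are classical \cite{LM,CMM,MPT,PT}; see \cite{CSZ} for bounds on the critical parameter. In higher dimensions, Bonheure and Hamel \cite{BH} proved one--dimensional symmetry of transition layers for the double well when $q\le-4$, where a maximum principle is available. Ignat and Zorgati \cite{IZ} studied the optimality of the uniform state under a mass constraint, and the local stability of particular patterns can be verified with computer assistance \cite{vdBB}. We are not aware of an earlier identification of the non--constant global minimisers of \eqref{eq:energy} with a double well potential for $n\ge2$.

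Striped ground states are known for several models with long range repulsion near a critical parameter. We refer to \cite{GS} for lattice systems, to \cite{DR19,DKR} for anisotropic sharp and diffuse energies, and to \cite{DR24} for isotropic sharp interface energies with power law kernels. The closest result is due to Reggiani \cite{Reg}. He proved that lamellae are the ground states of the sharp interface Ohta--Kawasaki and Yukawa energies for $2\le n\le7$, in the whole supercritical range. This covers the model of \cite{BKM} with the Helmholtz kernel at volume fraction $\frac12$. His proof uses that $u$ takes only two values, so that the energy is controlled by the autocorrelation function. As noted in \cite{BKM}, this structure is lost for diffuse interfaces.

Our method is different, and draws on several classical ideas. These are fields of extremals, shooting from a maximum at a fixed value of the Hamiltonian \cite{PT}, reflection at zeros \cite{MPT,GLL}, and the Bochner identity as used by Reilly \cite{Rei}. Divergence fields were used to bound second order energies in \cite{JK}. The new ingredients are the choice of the weight in the Bochner identity and the estimate in Proposition \ref{prop:key}, which shows that this weight is admissible.

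\paragraph{Structure of the paper}
Section \ref{sec:results} contains the results and an outline of the argument. Section \ref{sec:arcs} is devoted to the one--dimensional Euler--Lagrange equation. In Section \ref{sec:proofs} we construct the calibration, rewrite the energy and prove the results. Two elementary lemmas are proved in the Appendix.

\paragraph{Notation}
A flat torus is a quotient $\T=\R^n/\mathcal L$ by a lattice of full rank, and $\mathcal L^*=\{k\in\R^n:k\cdot\mathcal L\subset\Z\}$ is the dual lattice. Averages are denoted by $\fint$, and $f^\pm=\max\{\pm f,0\}$. The letters $c,C$ denote positive constants which may change from line to line.

\section{Statement and discussion of the main results}\label{sec:results}

Let $n\ge1$ and $q,\rho\in\R$, and put $W(s):=(s^2-\rho)^2$. For a flat torus $\T$ and $u\in H^2(\T)\cap L^4(\T)$, the energy per volume is
\[
F_q[u]:=\fint_\T(\Delta u)^2-q|\nabla u|^2+W(u)\ dx .
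\]
Thus $F_{q,\eps}[u]=\eps^{-1}F_q[u(\eps\,\cdot)]$. We define two quantities by the \emph{one--dimensional} problem:
\[
e(q):=\inf\big\{F_q[w]:\ l>0,\ w\in H^2(\R/l\Z)\big\},\qquad
\qc:=\sup\{q:\ e(q)=\min W\}.
\]
The function $e$ is finite, concave and non--increasing, and $e(q)=\min W$ exactly for $q\le\qc$. Let $q_*$ be the value of $\qc$ for $\rho=1$. By Lemma \ref{lem:1d} we have $0<q_*^2\le4\sqrt6-8$, and
\[
\qc=q_*\sqrt\rho\quad\text{for }\rho>0,\qquad \qc=\sqrt{8|\rho|}\quad\text{for }\rho\le0 .
\]
We speak of the \emph{patterned regime} if $q>\qc$, or if $q=\qc$ and $\rho>0$. All other parameters form the \emph{uniform regime}.

\begin{theorem}[Ground states]\label{thm:main}
For every flat torus $\T=\R^n/\mathcal L$ and every $u\in H^2(\T)\cap L^4(\T)$,
\begin{equation}\label{eq:main}
F_q[u]\ge e(q).
\end{equation}
A constant gives equality if and only if $q\le\qc$ and $u=\pm\sqrt{\rho^+}$. Moreover:
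\begin{enumerate}
\item In the uniform regime, no other function gives equality.
\item In the patterned regime, there are $\ell>0$ and an $\ell$--periodic function $U:\R\to\R$, depending only on $q$ and $\rho$, such that a non--constant $u$ gives equality if and only if
\[
u(x)=U(\ell\,k\cdot x+x_0)\qquad\text{with } x_0\in\R,\quad k\in\mathcal L^*,\quad |k|=1/\ell .
\]
The profile $U$ is even and satisfies $U(\cdot+\frac\ell2)=-U$. It is positive, strictly decreasing and strictly concave on $(0,\frac\ell4)$.
\end{enumerate}
\end{theorem}

The stripes have mean zero, so they are also the ground states under the constraint $\fint u=0$. In the usual normalisation $\fint(u+\Delta u)^2-ru^2+u^4$ of the Swift--Hohenberg energy, stripes are ground states exactly for $0<r\le1+8/q_*^2$.

For the following consequences we take $\rho=1$. The first one gives the optimal constant in the periodic version of the interpolation inequality of \cite{CDFL,CSZ}. Recall that $\|\Delta u\|_{L^2}=\|\nabla^2u\|_{L^2}$ on a torus.

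\begin{corollary}[Sharp interpolation inequality]\label{cor:interp}
For all $\eps>0$ and $u\in H^2(\T^n)\cap L^4(\T^n)$,
\begin{equation}\label{eq:interp}
q_*\int_{\T^n}\eps|\nabla u|^2\ dx\le\int_{\T^n}\frac1\eps(u^2-1)^2+\eps^3(\Delta u)^2\ dx .
\end{equation}
The constant $q_*$ is optimal in every dimension, and is attained by a non--constant function for suitable $\eps$.
\end{corollary}

\begin{corollary}[Compactness and fine scale patterns]\label{cor:eps}
Let $W(s)=(s^2-1)^2$.
\begin{enumerate}
\item Let $q<q_*$. If $\eps\to0$ and $\sup_\eps F_{q,\eps}[u_\eps]<\infty$, then a subsequence of $u_\eps$ converges in $L^1(\T^n)$ to a function in $BV(\T^n,\{\pm1\})$.
\item Let $q\ge q_*$. Then this compactness property fails, and
\[
\frac{e(q)}\eps\le\min F_{q,\eps}\le\frac{e(q)}\eps+C\eps\qquad\text{for }0<\eps\le1 .
\]
If $\eps\ell|k|=1$ for some $k\in\Z^n$, then the non--constant minimisers are exactly the stripes $U(\ell\,k\cdot x+x_0)$ with such $k$.
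\end{enumerate}
\end{corollary}

In particular, fine scale patterns are minimisers already at $q=q_*$. This is the analogue for \eqref{eq:energy} of the conjecture in \cite{BKM}.

\paragraph{Strategy of the proofs}
We bound the energy density on $\{u>0\}$ from below by the divergence of a field
\[
X=-S\,\frac{\nabla u}{|\nabla u|}+\Big(1-\frac{T}{|\nabla u|^2}\Big)\big(\Delta u\,\nabla u-\nabla^2u\,\nabla u\big),
\]
where $S$ and $T$ are functions of $u$ and $p=|\nabla u|$. The function $S$ is the action along one--dimensional solutions which descend from a maximum. In one dimension it would suffice. In higher dimensions it produces a term which is linear in the mean curvature of the level sets and has no sign. The second part of $X$ removes this term if $T$ is the primitive of $S$ along the same solutions. What remains is a quadratic form, which is non--negative if
\begin{equation}\label{eq:admissible}
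\tfrac14(\partial_pT)^2\le T\le p^2 .
\end{equation}
We use the same field for $-u$ on $\{u<0\}$. On the nodal set the curvature terms from the two sides cancel, and only $2S\ge0$ is left.

The second inequality in \eqref{eq:admissible} is ensured by stopping each solution at a suitable point. The first one is the heart of the proof. We obtain it by comparing the family of solutions with the dilations of a single one about a well chosen level.

\paragraph{Relation to the non--local model}
Consider \eqref{eq:nonlocal} with $W(s)=\tau(s^2-1)^2$, where $\tau>0$ measures the depth of the wells. Let $\bar q(\tau)$ be the supremum of all $q<1$ such that $\FF_{q,\eps}\ge0$ on $H^1(\T^n)\cap L^4(\T^n)$ for all $\eps>0$. The sharp interface model suggests a critical value of the form $1-c/\tau$, which has the wrong sign for small $\tau$ \cite[Section 2]{BKM}. The correct behaviour is governed by $q_*$.

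\begin{corollary}[Critical parameter for shallow wells]\label{cor:nonlocal}
In every dimension,
\[
q_*\sqrt\tau-4\tau\le\bar q(\tau)\le q_*\sqrt\tau\qquad\text{for all }\tau>0 .
\]
\end{corollary}

We do not determine the exact ground states of \eqref{eq:nonlocal}. Nor do we treat asymmetric potentials or a non--zero prescribed mean. In those cases hexagonal phases are expected for part of the parameters, and our proof uses the symmetry $u\mapsto-u$ in an essential way.

\section{Arcs of the Euler--Lagrange equation}\label{sec:arcs}

From here until the end of Section \ref{subsec:identity} we work in the patterned regime. Then $q>0$, and
\[
V:=W-e(q),\qquad R:=\sqrt V
\]
satisfy $V\ge0$ and $V(0)>0$. Beyond this, the definition of $e(q)$ enters only through the inequality
\begin{equation}\label{eq:reflect}
\int_0^l(w'')^2-q(w')^2+V(w)\ dx\ge0\qquad\text{if }w\in H^2(0,l),\quad w'(0)=0,\quad w(l)=0 .
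\end{equation}
It holds because even reflection at $0$ and odd reflection at $l$ extend $w$ to a $4l$--periodic $H^2$ function. The properties of the quartic which we need are collected in the next lemma, proved in the Appendix.

\begin{lemma}[Properties of the potential]\label{lem:potential}
There is $\alpha_0>0$ such that $2R'<q$ a.e.\ on $(0,\alpha_0)$, while $R>0$ and $2R'>q$ on $(\alpha_0,\infty)$. For $\alpha>\alpha_0$ let
\[
\lambda_\alpha:=\alpha-\frac{R(\alpha)}{R'(\alpha)},\qquad
D_\alpha(s):=V(s)-\tfrac12(s-\lambda_\alpha)V'(s),\qquad
\bar D_\alpha:=D_\alpha-D_\alpha^- .
\]
Then $D_\alpha(\alpha)=0$, and for all $s\in[0,\alpha]$:
\begin{enumerate}
\item\label{it:pot1} $D_\alpha(s)\ge0$ if $s\ge\lambda_\alpha$.
\item\label{it:pot2} $\displaystyle\int_s^\alpha D_\alpha\ge0$ and $\displaystyle\int_s^\alpha\Big(\int_\sigma^\alpha\bar D_\alpha\Big)\,d\sigma\ge0$.
\end{enumerate}
\end{lemma}

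We will use \ref{it:pot2} together with the following consequence of integration by parts:
\begin{equation}\label{eq:weight}
\int_0^xG'\phi\ge0\qquad\text{if } G\ge0,\ \ \phi\ge0,\ \ \phi'\le0\text{ on }(0,x]\text{ and }(G\phi)(0^+)=0 .
\end{equation}

For $\alpha>\alpha_0$ let $y=y_\alpha$ be the solution of
\begin{equation}\label{eq:ode}
y''''+qy''+\tfrac12V'(y)=0,\qquad (y,y',y'',y''')(0)=(\alpha,0,-R(\alpha),0).
\end{equation}
It is an even function of $x$. Along it we abbreviate $V(y)$, $V'(y)$ and $R(y)$ by $V$, $V'$ and $R$, and we set
\[
p:=-y',\qquad b:=p',\qquad S:=\int_0^x(b^2-qp^2+V),\qquad T:=\int_0^xS,\qquad\Sigma:=2pb-S .
\]
The equation reads $b''+qb=\frac12V'$. Hence $2pb'-b^2+qp^2+V$ is constant, and it vanishes at $x=0$. This gives
\begin{equation}\label{eq:first}
2pb'=b^2-qp^2-V,\qquad\Sigma'=2(b^2-V),\qquad(p^2-T)'=\Sigma .
\end{equation}

\begin{definition}[Arcs]
Let $(0,x_\alpha)$ be the largest interval of this form on which $y_\alpha$ exists, $y>0$ and $\Sigma>0$. The curve $(y,p):(0,x_\alpha]\to\R^2$ is called the arc with amplitude $\alpha$.
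\end{definition}

\begin{lemma}[Shape of the arcs]\label{lem:shape}
We have $0<x_\alpha<\infty$, and $x_\alpha$ depends continuously on $\alpha$. On $(0,x_\alpha]$ the following holds.
\begin{enumerate}
\item $p>0$, $S\ge0$ and $0\le T<p^2$. Moreover $b>0$, except possibly at $x_\alpha$.
\item\label{it:shape2} $b>R$ as long as $y\ge\alpha_0$. If $\Sigma(x_\alpha)=0$, then $b<R$ and $\Sigma'<0$ at $x_\alpha$.
\item\label{it:shape3} If $\rho>0$, then $x_\alpha\le2\pi/\sqrt q$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as $p>0$ and $y\ge0$, the function $m:=(b-R)/p$ satisfies $m(0^+)=0$ and, by \eqref{eq:first},
\begin{equation}\label{eq:m}
m'=R'(y)-\tfrac q2-\tfrac12m^2 .
\end{equation}
So $m\exp(\frac12\int_0^xm)$ increases strictly while $y>\alpha_0$ and decreases strictly afterwards. Therefore $b>R$ while $y\ge\alpha_0$, and once $b<R$ this inequality persists. In particular $x_\alpha>0$.

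We claim that $S(x)\ge0$ if $x\in(0,x_\alpha)$ and $b>0$ on $[0,x)$. For $\sigma\ge\alpha$ consider on $[0,x]$ the functions
\[
w_\sigma:=\sigma-\frac{R(\sigma)}{R(\alpha)}(\alpha-y),\qquad\text{which satisfy}\qquad
\partial_\sigma w_\sigma=\frac{R'(\sigma)}{R(\sigma)}(w_\sigma-\lambda_\sigma).
\]
Since $R$ grows quadratically, there is a first $\sigma_1>\alpha$ with $w_{\sigma_1}(x)=0$. For $\sigma\in[\alpha,\sigma_1]$ we have
\[
\frac d{d\sigma}\bigg[\frac1{V(\sigma)}\int_0^x(w_\sigma'')^2-q(w_\sigma')^2+V(w_\sigma)\bigg]
=-\frac{2R'(\sigma)}{R(\sigma)^3}\int_0^xD_\sigma(w_\sigma)\le0 .
\]
The sign follows from Lemma \ref{lem:potential} \ref{it:pot2} and \eqref{eq:weight}, with $G=\int_{w_\sigma}^\sigma D_\sigma$ and $\phi=1/|w_\sigma'|$. The bracket is non--negative at $\sigma_1$ by \eqref{eq:reflect}, and equals $S(x)/V(\alpha)$ at $\sigma=\alpha$. This proves the claim.

At a first zero of $b$ in $(0,x_\alpha)$ we would now have $2pb=S+\Sigma>0$, which is absurd. So $b>0$, $p>0$ and $S\ge0$ on $(0,x_\alpha)$. Since $y$ is concave and decreasing, $x_\alpha$ is finite, and since $y$ is bounded, the solution extends beyond $x_\alpha$. With \eqref{eq:first} we obtain (i). If $\Sigma(x_\alpha)=0$, then $\Sigma'<0$, that is $b<R$, at some earlier point and hence also at $x_\alpha$. This proves (ii).

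Thus at $x_\alpha$ one of the functions $y$ and $\Sigma$ has a simple zero. Also $\Sigma>0$ while $y\ge\alpha_0$. Continuous dependence on the initial data now shows that $x_\alpha$ is continuous.

Finally, if $\rho>0$ then $V\ge(y^2-\rho)^2$. By \eqref{eq:first}, the function $\tilde m:=(b+y^2-\rho)/p$ then satisfies $\tilde m'\le-2y-\frac12(q+\tilde m^2)$. So $\arctan(\tilde m/\sqrt q)$ decreases at a rate of at least $\sqrt q/2$, which gives (iii).
\end{proof}

We next study the dependence on $\alpha$. Let $J:=\partial_\alpha y$. The Jacobian of $(\alpha,x)\mapsto(y,p)$ is
\[
\zeta:=bJ-pJ',\qquad\zeta(0)=R(\alpha)>0 .
\]
Where $x>0$ and $\zeta>0$ we may use $(y,p)$ as local coordinates, and we write $f_y,f_p$ for the corresponding partial derivatives. A prime still denotes $\partial_x$. Put
\[
\mu:=b_p,\qquad B:=b-p\mu,\qquad t:=\frac{T_p}{2p},\qquad\Lambda:=b^2-pb'=\tfrac12(b^2+qp^2+V).
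\]
For every smooth $f$ we have
\begin{equation}\label{eq:comm}
f_p=\frac{p\,\partial_\alpha f+Jf'}\zeta,\qquad f'=bf_p-pf_y,\qquad(f_p)'=(f')_p-\frac{f'}p+\frac Bp f_p ,
\end{equation}
where the third formula follows by differentiating the second. The first gives $\mu=\zeta'/\zeta$, so $\mu$ is smooth and odd near $x=0$. It also gives $t(0^+)=1$. Integrating by parts we find $\partial_\alpha S=2(b'+qp)J-2bJ'$, and with \eqref{eq:first} this yields the Hamilton--Jacobi relations
\begin{equation}\label{eq:HJ}
S_p=2b,\qquad pS_y=b^2+qp^2-V .
\end{equation}
The third formula in \eqref{eq:comm}, applied to $b$ and to $T$, gives
\begin{equation}\label{eq:mu}
\mu'=\frac{V-B^2}{p^2},\qquad t'=\frac\Sigma{2p^2}-\mu t .
\end{equation}
From the equation for $\mu$ we deduce
\begin{equation}\label{eq:B}
pB'=B(B+b)-\Lambda-V,\qquad p(B+b)'=B(B+b)-qp^2-2V .
\end{equation}

Now fix one arc, and write $\lambda=\lambda_\alpha$, $D=D_\alpha(y)$, $\bar D=\bar D_\alpha(y)$ and $v:=y-\lambda$. The following three functions measure how far $S$, $b$ and $T$ are from being homogeneous under dilations about the point $(\lambda,0)$. The number $\lambda$ is kept fixed in all partial derivatives.
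\begin{align*}
I&:=S-\tfrac12(pS_p+vS_y)=S-pb-v\,\frac{\Lambda-V}p,\\
\Omega&:=-I_p=vb_y-B=v\,\frac{\Lambda-bB}{p^2}-B,\\
\Pi&:=T-\tfrac12(pT_p+vT_y)=T-tp^2-v\Big(bt-\frac S{2p}\Big).
\end{align*}
They solve the triangular system
\begin{equation}\label{eq:system}
I'=D,\qquad p\,\Omega'=D+B\Omega,\qquad\Pi'=I+tp\,\Omega,\qquad I=\Omega=\Pi=0\ \text{ at }x=0 .
\end{equation}
Indeed, the first equation follows from $(\Lambda-V)/p=b'+qp$ and $b''+qb=\frac12V'$. It holds, with the same $\lambda$ and the same function $D$ of $y$, also on the neighbouring arcs, so the second equation follows from \eqref{eq:comm}. The third follows by inserting \eqref{eq:mu}. The initial values of $I$ and $\Pi$ are read off from their definitions, since $S/(2p)\to b(0)$ and $t\to1$. The function $\Omega=v(b\mu-b')/p-B$ is smooth and even near $0$. Its equation at $x=0$ gives $R(\alpha)\Omega(0)=-D_\alpha(\alpha)=0$, and hence $\Omega=O(x^2)$.

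\begin{lemma}[Absence of focal points]\label{lem:focal}
On $(0,x_\alpha]$ we have $\zeta>0$, $\mu>0$ and $t>0$. Moreover $I\ge0$ and $\Omega\ge0$ where $v\ge0$, and $B\le0$ where $v\le0$.
\end{lemma}

\begin{proof}
We argue on the largest initial subinterval of $(0,x_\alpha]$ on which $\zeta>0$. While $v\ge0$ we have $D\ge0$ by Lemma \ref{lem:potential} \ref{it:pot1}. Since $I'=D$ and $(\zeta\Omega/p)'=\zeta D/p^2$, we get $I\ge0$ and $\Omega\ge0$ there. Thus
\[
0\le I+p\,\Omega=\mu(p^2+vb)-\Sigma-v\,\frac{b^2-V}p .
\]
At points with $v\ge0$ and $b\ge R$ we have $\Sigma>0$ by Lemma \ref{lem:shape} \ref{it:shape2}, and therefore $\mu>0$. This includes all small $x$. At a zero of $\mu$ with $b<R$, equation \eqref{eq:mu} gives $\mu'>0$. So $\mu$ has no first zero while $v\ge0$.

If $v$ reaches $0$, then $B=-\Omega\le0$ at this point. By \eqref{eq:B}, $B'<0$ at every zero of $B$. Hence $B<0$ and $\mu=(b-B)/p>0$ where $v<0$. It follows that $\zeta$ is increasing, so the subinterval is all of $(0,x_\alpha]$. Finally $(\zeta t)'=\zeta\Sigma/(2p^2)\ge0$ gives $t>0$.
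\end{proof}

We can now prove the first inequality in \eqref{eq:admissible}.

\begin{proposition}[Main estimate]\label{prop:key}
On every arc, $t^2p^2\le T$.
\end{proposition}

\begin{proof}
By continuity it suffices to work on $(0,x_\alpha)$. For a double well, $D$ may be negative near the bottom of the well. The first two steps deal with this.

\smallskip
\emph{Step 1: We have $I\ge0$ and $\int_0^x\int_0^{x'}\bar D\,dx''dx'\ge0$.}
The first inequality is \eqref{eq:weight} with $G=\int_y^\alpha D_\alpha$ and $\phi=1/p$. For the second, let $G_1:=\int_0^xp\bar D$ and $G_2:=\int_0^xpG_1$. Then $G_1=O(x^4)$ and $G_2=O(x^6)$, and $G_2\ge0$ by Lemma \ref{lem:potential} \ref{it:pot2}. The function $b/p^3$ is decreasing, because $pb'\le b^2/2$. So \eqref{eq:weight} gives
\[
\int_0^x\bar D=\frac{G_1}p+\int_0^xG_2'\,\frac b{p^3}\ \ge\ \frac{G_1}p=\frac{G_2'}{p^2}.
\]
We integrate this and apply \eqref{eq:weight} once more, with $\phi=1/p^2$.

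\smallskip
\emph{Step 2: With $a:=-vb/p^2$ we have}
\begin{equation}\label{eq:step2}
p\,\Omega\ge-\int_0^xD^-,\qquad\text{and}\qquad Z:=S-pb-(1-a)pB\ge0\ \text{ where }v\le0 .
\end{equation}
The function $B+b$ is positive at $x=0$, and by \eqref{eq:B} its derivative is negative at each of its zeros. So it is positive on an initial interval and non--positive afterwards. By \eqref{eq:system},
\[
(p\,\Omega)'=D+(B+b)\Omega .
\]
Hence $g:=p\,\Omega-I$ solves $g'=(B+b)\Omega=(B+b)(g+I)/p$. For small $x$ we have $\Omega\ge0$ and so $g\ge0$. Since $I\ge0$, Gronwall's lemma gives $g\ge0$, and thus $\Omega\ge0$, on the whole initial interval. We conclude that
\begin{equation}\label{eq:sign}
(B+b)\Omega\ge0\qquad\text{wherever }\Omega<0 .
\end{equation}
So $(p\,\Omega)'\ge-D^-$ on $\{\Omega<0\}$, which proves the first claim.

For the second claim, note that $(p(1-a))'=-v\Lambda/p^2$. Since $a=0$ at $v=0$, we get $a<1$ where $v\le0$. From the definitions and \eqref{eq:system},
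\[
Z=I+p\,\Omega-\frac{vV}p,\qquad Z'=(3-a)V+(B+b)\Omega .
\]
At $v=0$ we have $Z\ge0$ by Lemma \ref{lem:focal}. At a point with $v\le0$ and $Z<0$ we must have $\Omega<0$, and then $Z'\ge0$ by \eqref{eq:sign}. So $Z$ cannot become negative.

\smallskip
\emph{Step 3: Conclusion.}
Let $\vartheta:=T/p^2$ and $\kappa:=S/(2pb)$. Both lie in $[0,1)$, and
\begin{equation}\label{eq:Pi}
\Pi=p^2\big(\vartheta-t+a(t-\kappa)\big).
\end{equation}
For small $x$ we have $a<0$, and $\Pi\ge0$ by \eqref{eq:system} and Lemma \ref{lem:focal}. Hence $t\le\max\{\vartheta,\kappa\}<1$ there. Let $(0,x_1)\subset(0,x_\alpha)$ be the largest initial interval on which $t<1$. On it, \eqref{eq:system} and \eqref{eq:step2} give $\Pi'\ge\int_0^x\bar D$, so $\Pi\ge0$ by Step 1.

The function $N:=T-t^2p^2$ vanishes at $x=0$, and by \eqref{eq:mu}
\[
N'=2pb\,\Phi,\qquad\Phi:=\kappa-(1-\kappa)t-t^2\frac Bb .
\]
Consider a point of $(0,x_1)$ with $N<0$, that is $\vartheta<t^2$. By \eqref{eq:Pi} we have $a(t-\kappa)>t(1-t)>0$ at this point. There are two cases.

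If $a<0$, then $t<\kappa$. Since $B<b$ by Lemma \ref{lem:focal}, we get $\Phi\ge(\kappa-t)(1+t)>0$.

If $a>0$, then $v<0$ and so $B\le0$. Moreover $at>t(1-t)$, that is $t>1-a$. With $Z\ge0$ we obtain
\[
-t\frac Bb\ \ge\ -(1-a)\frac Bb\ \ge\ 1-2\kappa,\qquad\text{and so}\qquad\Phi\ge\kappa(1-t)\ge0 .
\]

Thus $N'\ge0$ wherever $N<0$, which shows $N\ge0$ on $(0,x_1)$. In particular $t(x_1)^2\le\vartheta(x_1)<1$, and hence $x_1=x_\alpha$.
\end{proof}

\section{Calibration and optimality of stripes}\label{sec:proofs}

\subsection{Construction of the calibration}

We now turn $S$ and $T$ into functions on the quadrant $\QQ:=\{(y,p):y>0,\ p>0\}$. We write $f_*(\alpha)$ for the value of a quantity $f$ at the end point $x_\alpha$, and a dot for $d/d\alpha$. Wherever $x_\alpha$ is differentiable we have $\dot y_*=J-p\dot x_\alpha$ and $\dot p_*=-J'+b\dot x_\alpha$, so that
\begin{equation}\label{eq:end}
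p_*\dot p_*+b_*\dot y_*=\zeta_*>0 .
\end{equation}

\begin{lemma}[The field of arcs]\label{lem:field}
There is $\alpha_1>\alpha_0$ such that $y_*=0$ on $[\alpha_1,\infty)$ and $y_*:(\alpha_0,\alpha_1)\to(0,\alpha_0)$ is a decreasing diffeomorphism. Define $P$ on $(0,\alpha_0)$ by $P(y_*)=p_*$, and let
\[
\Qi:=\{(y,p):0<y<\alpha_0,\ 0<p<P(y)\},\qquad\Qo:=\QQ\setminus\Qi .
\]
Then $P(y)\to0$ as $y\to\alpha_0$, and the arcs, intersected with $\QQ$, form a partition of $\Qo$. The functions $S,T,b,t$ are smooth on $\Qo$ up to the graph of $P$, and $b$ is bounded on bounded sets.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:shape}, $y_*$ is continuous and $y_*<\alpha_0$. By Lemma \ref{lem:focal}, both $p$ and $\Sigma$ increase with $\alpha$ at a fixed level $y$: the derivatives are $\zeta/p$ and $\Sigma_p\,\zeta/p=2\mu\zeta$. Where $y_*>0$, the arc ends at a simple zero of $\Sigma$, at which $\Sigma$ increases with $y$ along the arc. The implicit function theorem shows that $y_*$ is smooth there, with $\dot y_*<0$. In particular, once $y_*$ vanishes it stays zero.

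We claim that $(y_*,p_*)\to(\alpha_0,0)$ as $\alpha\downarrow\alpha_0$, and that $b$ stays bounded on these arcs. If $V(\alpha_0)>0$, then \eqref{eq:m} shows that the solution of \eqref{eq:ode} with $\alpha=\alpha_0$ has $0<b<R$, and so $\Sigma<0$, for all small $x>0$. Hence $x_\alpha\to0$. If $V(\alpha_0)=0$, then $\rho>0$. In this case $x_\alpha$ is bounded by Lemma \ref{lem:shape} \ref{it:shape3}, and $y_\alpha$ converges to the constant solution $\alpha_0$ in $C^2$ on bounded intervals. The claim follows in both cases.

At a level $y\ge\alpha_0$, the inequality $b>R$ gives
\begin{equation}\label{eq:large}
p^2\ge2\int_y^\alpha R\ \longrightarrow\ \infty\qquad\text{as }\alpha\to\infty .
\end{equation}
Let $\bar p$ be the value of $p$ at the level $\alpha_0$. At this level $\Sigma$ is positive and increasing in $\alpha$. On the rest of the arc it decreases by at most $(2/\bar p)\int_0^{\alpha_0}V$, by \eqref{eq:first}. Hence $\Sigma_*>0$ and $y_*=0$ for large $\alpha$. This proves the existence of $\alpha_1$.

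Fix a level $y>0$. The arcs which meet it are those with $\alpha>y$ if $y\ge\alpha_0$, and those with $\alpha\ge y_*^{-1}(y)$ if $y<\alpha_0$. Along this interval of amplitudes, $p$ increases strictly from $0$, respectively from $P(y)$, to infinity. So the arcs partition $\Qo$. Smoothness follows from $\zeta>0$. By \eqref{eq:large}, a bounded set meets only arcs of bounded amplitude, and on these $b$ is bounded.
\end{proof}

It remains to fill $\Qi$. For $0<y<\alpha_0$ let
\[
\gamma(y):=b(y,P(y)),\qquad\xi(y,p):=p^2-2\int_y^{\alpha_0}\gamma .
\]
By Lemma \ref{lem:shape} we have $0\le\gamma<R$. On the graph of $P$, the function $K:=p^2-T$ satisfies $K_p=2p(1-t)$ and $K'=\Sigma=0$, and hence $K_y=2b(1-t)$. So \eqref{eq:end} gives
\[
\dot\xi_*=2\zeta_*>0,\qquad\dot K_*=2(1-t_*)\zeta_*\qquad\text{on }(\alpha_0,\alpha_1).
\]
Both $\xi_*$ and $K_*$ tend to $0$ as $\alpha\downarrow\alpha_0$. We may therefore define a Lipschitz function $k\ge0$ by $k(\xi_*)=K_*$ and $k=0$ on $(-\infty,0]$. It satisfies $k'(\xi_*)=1-t_*$, and we put $k'(0):=0$. On $\Qi$ we set
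\[
S:=2p\gamma(y),\qquad T:=p^2-k(\xi),\qquad b:=\gamma(y),\qquad t:=1-k'(\xi).
\]
On all of $\QQ$ we define
\[
\vartheta:=T/p^2,\qquad E:=V-qp^2+pS_y-b^2 .
\]

\begin{proposition}[Properties of the calibration]\label{prop:cal}
The function $S$ is $C^1$ in $\QQ$, and $b$ and $T$ are locally Lipschitz. Away from the curve $\{\xi=0\}\subset\Qi$, the function $T$ is $C^1$. Moreover:
\begin{enumerate}
\item\label{it:cal1} $S_p=2b$, $\ T_p=2pt\ $ and $\ T_y=2bt-S/p$.
\item\label{it:cal2} $0\le S\le2pb$, $\ t>0\ $ and $\ t^2\le\vartheta\le1$.
\item\label{it:cal3} In $\Qo$ we have $E=0$ and $\vartheta<1$. In $\Qi$ we have $0<E\le V$.
\end{enumerate}
In particular, $S$ and $T$ extend to Lipschitz functions on $[0,C]\times[c,C]$ for all $0<c<C$.
\end{proposition}

\begin{proof}
On the graph of $P$ we have $S=2pb$. So the two definitions of $S$, $T$, $S_p$ and $T_p$ agree there. Since $\partial_p$ is transversal to the graph, the full gradients agree, and this gives the regularity statements.

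In $\Qo$, assertions (i)--(iii) follow from \eqref{eq:HJ}, from $T'=S$, and from Lemmas \ref{lem:shape} and \ref{lem:focal} and Proposition \ref{prop:key}.

In $\Qi$, (i) follows from the definitions. The function $E=V-\gamma^2+p^2(2\gamma'-q)$ is affine in $p^2$ and vanishes at $p=P(y)$. Hence $E=(V-\gamma^2)(1-p^2/P^2)$, which gives (iii). To prove (ii), note first that $t=\vartheta=1$ where $\xi\le0$. If $\xi(y,p)>0$, then $\xi(y,p)=\xi(\tilde y,P(\tilde y))$ for some $\tilde y\in(y,\alpha_0)$, and
\[
p^2=P(\tilde y)^2+2\int_y^{\tilde y}\gamma\ \ge\ P(\tilde y)^2 .
\]
The functions $t$ and $K$ take the same values at the two points. Therefore $\vartheta=1-K/p^2\ge\vartheta(\tilde y,P(\tilde y))\ge t^2$.

Finally, (i)--(iii) and the bound on $b$ show that $\nabla S$ and $\nabla T$ are bounded on $(0,C]\times[c,C]$.
\end{proof}

\subsection{Reformulation of the energy}\label{subsec:identity}

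Let $u$ be a function on $\T$ and let $A_u:=\{u\ne0,\ \nabla u\ne0\}$. On $A_u$ we put $p=|\nabla u|$ and $\nu=\sgn(u)\nabla u/p$. With respect to $\R^n=\R\nu\oplus\nu^\perp$ we write
\[
\sgn(u)\nabla^2u=\begin{pmatrix}\beta&d^T\\ d&M\end{pmatrix},\qquad h:=\tr M .
\]
We evaluate $S,T,b,t,\vartheta,E$ at $(|u|,p)$ and define
\[
\mathcal R[u]:=E+(\beta+b+th)^2+(\vartheta-t^2)h^2+(1-\vartheta)|M|^2+2(1-t)|d|^2 .
\]
By Proposition \ref{prop:cal}, each of the five terms is non--negative.

\begin{lemma}[Representation of the excess energy]\label{lem:identity}
For every $u\in C^\infty(\T)$,
\begin{equation}\label{eq:identity}
\begin{aligned}
|\T|\big(F_q[u]-e(q)\big)=\int_{A_u}\mathcal R[u]\ dx&+\int_{\{\nabla u=0\}}(\Delta u)^2+V(u)\ dx\\
&+2\int_{\{u=0,\ \nabla u\ne0\}}S(0,|\nabla u|)\ d\mathcal H^{n-1}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $L:=(\Delta u)^2-qp^2+V(u)$. On $A_u\cap\{u>0\}$ we define
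\[
Y:=\Delta u\,\nabla u-\nabla^2u\,\nabla u=p(h\nu-d),\qquad X:=-S\nu+(1-\vartheta)Y .
\]
We have $\nabla p=\beta\nu+d$ and $\dv\nu=h/p$, and the Bochner identity reads
\[
\dv Y=(\Delta u)^2-|\nabla^2u|^2=h^2-|M|^2+2(\beta h-|d|^2).
\]
Using Proposition \ref{prop:cal} \ref{it:cal1} and $p\,\vartheta_p=2(t-\vartheta)$, we obtain
\begin{align*}
\dv(S\nu)&=pS_y+2b\beta+\frac Sp\,h,\\
\dv\big((1-\vartheta)Y\big)&=(1-\vartheta)(h^2-|M|^2)+2(1-t)(\beta h-|d|^2)-\Big(2bt-\frac Sp\Big)h .
\end{align*}
The chain rule is valid a.e.\ also on the set where $\xi(u,p)=0$, since the gradients of $\xi(u,p)$ and $k(\xi(u,p))$ vanish a.e.\ on it. Inserting $\Delta u=\beta+h$ we find
\begin{equation}\label{eq:pointwise}
L=\dv X+\mathcal R[u]\qquad\text{a.e.\ in }A_u\cap\{u>0\}.
\end{equation}

For $\delta>0$ let $\eta:=\min\{(p/\delta-1)^+,1\}$. The field $\eta X$ is Lipschitz up to the nodal set, which is a smooth hypersurface near the support of $\eta$. The outer normal of $\{u>0\}$ is $-\nu$. Hence
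\[
\int_{\{u>0\}}\eta\,\big(L-\mathcal R[u]\big)=\int_{\{u=0\}}\eta\,\big(S-(1-\vartheta)ph\big)\,d\mathcal H^{n-1}-\int_{\{u>0\}}X\cdot\nabla\eta .
\]
Since $|X|\le Cp$, the last integral is at most $C\,|\{\delta<p<2\delta\}|$ in modulus, and this tends to $0$ with $\delta$. We add the same identity for $-u$. On the nodal set $p$, $S$ and $\vartheta$ are unchanged while $h$ changes sign, so the terms containing $h$ cancel. As $\delta\to0$, dominated convergence for $L$ and monotone convergence for the other terms give \eqref{eq:identity}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement about constants follows from the definition of $\qc$. In Steps 1--4 we consider the patterned regime.

\smallskip
\emph{Step 1: Lower bound.} The right hand side of \eqref{eq:identity} is non--negative, and smooth functions are dense in $H^2\cap L^4$. This proves \eqref{eq:main}.

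\smallskip
\emph{Step 2: Ground states are one--dimensional.} Let $u$ be non--constant with $F_q[u]=e(q)$. Choose smooth $u_j\to u$ in $H^2\cap L^4$ such that $u_j$, $\nabla u_j$ and $\nabla^2u_j$ converge a.e. By \eqref{eq:identity}, $\int_{A_{u_j}}\mathcal R[u_j]\to0$. Since $E$ is continuous, Fatou's lemma and Proposition \ref{prop:cal} \ref{it:cal3} show that $(|u|,p)\in\Qo$ a.e.\ in $A_u$. All coefficients of $\mathcal R$ are continuous near each point of $\Qo$, so Fatou's lemma also gives $\mathcal R[u]=0$ a.e.\ in $A_u$. As $t^2\le\vartheta<1$ in $\Qo$, we conclude that
\begin{equation}\label{eq:rigid}
(|u|,p)\in\Qo\qquad\text{and}\qquad\nabla^2u=-\sgn(u)\,b(|u|,p)\,\nu\otimes\nu\qquad\text{a.e.\ in }A_u .
\end{equation}
Outside $A_u$ we have $\nabla^2u=0$ a.e.

We next show that $u$ is smooth, which needs an argument in high dimensions. The function $z:=-\Delta u$ solves the Euler--Lagrange equation $-\Delta z=qz-\frac12W'(u)\in L^1$. By \eqref{eq:rigid}, $\sgn z=\sgn u$ a.e.\ where $z\ne0$. Kato's inequality \cite{Kato} states that $\Delta|z|\ge\sgn(z)\Delta z$ in the sense of distributions if $z,\Delta z\in L^1$. It yields
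\[
(1-\Delta)|z|\le(1+q)|z|+C .
\]
Applying the positive operator $(1-\Delta)^{-1}$ finitely many times, we get $z\in L^\infty$. So $u$ is bounded, and therefore smooth. As a smooth solution of an analytic elliptic equation, it is analytic \cite{Mor}.

By \eqref{eq:rigid}, $\nu$ is constant on a ball in $A_u$. By analyticity, $u(x)=w(\omega\cdot x)$ on $\R^n$ for some unit vector $\omega$. The function $w$ is periodic and solves the differential equation in \eqref{eq:ode}.

\smallskip
\emph{Step 3: Identification of the profile.} Replacing $u$ by $-u$ if necessary, we find an interval on which $w>0>w'$. By \eqref{eq:rigid}, on this interval $(w,-w')$ is an integral curve in $\Qo$ of the locally Lipschitz field $(-p,b)$. So are the arcs. Hence $w$ is a translate of some $y_\alpha$.

Suppose that $\alpha<\alpha_1$. At $x_\alpha$, \eqref{eq:end} gives $(p-P(y))'=\zeta_*/\dot y_*<0$. So the solution enters $\Qi$, in contradiction to \eqref{eq:rigid}. Thus $\alpha\ge\alpha_1$, and the arc reaches $y=0$. The last term in \eqref{eq:identity} vanishes, so $S_*(\alpha)=0$.

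On $(\alpha_1,\infty)$ we have $\dot p_*>0$, $\dot b_*=\mu_*\dot p_*>0$ and $\dot S_*=2b_*\dot p_*$. Since $b_*\ge0$ and $S_*\ge0$ at $\alpha_1$, it follows that $S_*>0$ on $(\alpha_1,\infty)$. Therefore $\alpha=\alpha_1$. By continuity $\Sigma_*(\alpha_1)=0$, and hence $2p_*b_*=S_*+\Sigma_*=0$.

So $U:=y_{\alpha_1}$ and $U''$ both vanish at $x_{\alpha_1}$. By uniqueness for the differential equation, $U$ is odd about this point. With $\ell:=4x_{\alpha_1}$, the function $U$ has minimal period $\ell$ and the shape stated in the theorem. Note that $-U$ is a translate of $U$. The periodicity of $u$ forces $\omega/\ell\in\mathcal L^*$.

\smallskip
\emph{Step 4: The stripes give equality.} By Steps 2 and 3 with $n=1$, it suffices to find one non--constant periodic function on $\R$ with energy $e(q)$. For $q>\qc$ it is provided by Lemma \ref{lem:1d}.

Let now $\rho>0$ and $q_j\downarrow\qc$, and let $U_j$ and $\ell_j$ be the corresponding profiles and periods. Since $e(q_j)<0$, Wirtinger's inequality gives $\ell_j\ge2\pi/\sqrt{q_j}$. Lemma \ref{lem:shape} \ref{it:shape3} gives $\ell_j\le8\pi/\sqrt{q_j}$. The functions $U_j(\ell_j\,\cdot)$ are bounded in $H^2(\R/\Z)$ by \eqref{eq:coercive} below. A weak limit yields a periodic function $w$ which has a zero and satisfies $F_{\qc}[w]\le0=e(\qc)$. It is not constant, since $W(0)>0$.

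\smallskip
\emph{Step 5: The uniform regime.} If $\rho>0$ and $q<\qc$, then Step 1 gives
\[
F_q[u]=F_{\qc}[u]+(\qc-q)\fint|\nabla u|^2\ge(\qc-q)\fint|\nabla u|^2 .
\]
If $\rho\le0$ and $q\le\sqrt{8|\rho|}$, then $\sigma^4-q\sigma^2+2|\rho|\ge0$ for all $\sigma\in\R$, and Plancherel's identity gives $F_q[u]\ge\rho^2+\fint u^4$. In both cases \eqref{eq:main} and (i) follow.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:interp} and \ref{cor:eps}]
Inequality \eqref{eq:interp} is \eqref{eq:main} with $q=q_*$, applied to $u(\eps\,\cdot)$. Equality holds for $u=U(\ell x_1)$ and $\eps=1/\ell$.

Let $q<q_*$, and choose $\sigma\in(0,1)$ with $\sigma q_*>q$. By \eqref{eq:interp},
\[
F_{q,\eps}[u]\ge\int_{\T^n}\frac{1-\sigma}\eps\,W(u)+(\sigma q_*-q)\,\eps|\nabla u|^2\ dx .
\]
Assertion (i) of Corollary \ref{cor:eps} is then the compactness theorem for the Modica--Mortola energy \cite{Mod}.

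Let $q\ge q_*$. The lower bound and the description of the minimisers follow from Theorem \ref{thm:main}. The function $\sigma\mapsto F_q[U(\sigma\,\cdot)]$ is a polynomial which attains its minimum $e(q)$ at $\sigma=1$. Take $j=\lceil1/(\eps\ell)\rceil$ and $u_\eps=U(\ell jx_1)$. This corresponds to $\sigma=\eps\ell j=1+O(\eps)$, so $F_{q,\eps}[u_\eps]\le e(q)/\eps+C\eps\le C$. The functions $u_\eps$ converge weakly to $0$ and have a fixed positive $L^1$ norm. Hence no subsequence converges in $L^1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonlocal}]
Let $\sigma$ be $\eps$ times the modulus of the wave vector. The quadratic part of $\eps\FF_{q,\eps}$ has the symbol
\[
\frac{\sigma^4}{1+\sigma^2}-q\sigma^2=\frac{(1-q)\sigma^4-q\sigma^2}{1+\sigma^2}.
\]
The first form shows that $\bar q\ge0$. It also shows that $\FF_{q,\eps}\le\tau^{3/4}F_{q/\sqrt\tau,\ \eps\tau^{-1/4}}$, with $\rho=1$ on the right. If $q>q_*\sqrt\tau$, the minimum of the right hand side tends to $-\infty$ as $\eps\to0$, by Corollary \ref{cor:eps}. This proves the upper bound.

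Now let $0\le q\le q_*\sqrt\tau-4\tau$, so that $q<1$, and put $w:=(\mathbf 1-\eps^2\Delta)^{-1/2}u$. This is the convolution of $u$ with a probability density, so $\int w^4\le\int u^4$. Moreover $\int u^2=\int w^2+\eps^2|\nabla w|^2$. The second form of the symbol gives
\begin{align*}
\eps\FF_{q,\eps}[u]&\ge\int_{\T^n}\tau(w^2-1)^2+(1-q)\eps^4(\Delta w)^2-(q+2\tau)\eps^2|\nabla w|^2\ dx\\
&\ge\Big(q_*\sqrt{\tau(1-q)}-q-2\tau\Big)\int_{\T^n}\eps^2|\nabla w|^2\ dx ,
\end{align*}
where we used \eqref{eq:interp} with $\eps((1-q)/\tau)^{1/4}$ in place of $\eps$. The bracket is non--negative, because $\sqrt{1-q}\ge1-q_*\sqrt\tau$ and $q_*^2<2$.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:potential}]
On $(0,\sqrt{\rho^+})$ we have $R'\le0$. For $z=s^2>\rho^+$ we compute
\[
\frac4{R'(s)^2}=\frac1z\Big(1-\frac{e(q)}{(z-\rho)^2}\Big)=\frac1{z-\rho}+\frac{V(0)/z-\rho}{(z-\rho)^2}.
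\]
This decreases strictly to $0$. To see this, use the first expression and $e(q)\le0$ if $\rho>0$, and the second expression if $\rho\le0$. In the latter case it tends to infinity as $z\to0$. So $\alpha_0:=\inf\{s>\sqrt{\rho^+}:2R'(s)>q\}$ has the stated properties.

Let $\alpha>\alpha_0$, and write $\lambda=\lambda_\alpha<\alpha$ and $D=D_\alpha$. Clearly $D(\alpha)=0$. Since $D''(s)=-12s(s-\lambda)$, the function $D$ is concave on $[\lambda^+,\alpha]$. Also $D(\lambda^+)=V(\lambda^+)\ge0$. This proves (i).

If $\rho\le0$, then $V'\ge0$ on $[0,\infty)$. So $D\ge0$ on all of $[0,\alpha]$, and (ii) is trivial. If $\rho>0$, we may rescale $s$ so that $\rho=1$. Then
\[
D(s)\ge D(s)+e(q)=(1-s^2)(1+s^2-2\lambda s)=:D_1(s).
\]
For $\lambda\le1$ this is non--negative on $[0,1]$, and again $D\ge0$ on $[0,\alpha]$.

Let $\lambda>1$ and write $2\lambda=A+1/A$ with $A>\lambda$. Then $D_1(s)=(s^2-1)(A-s)(s-1/A)$ is positive on $(1,A)$. Hence $\alpha\ge A$, and $D\ge0$ on $[1,\alpha]$. Put $\delta:=1-1/A$ and $s=1-\delta r$. For $r>-1$ we have
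\[
D_1=2A\delta^3\,\psi(r)\,(r^3-r),\qquad\psi(r):=\Big(1-\frac{\delta r}2\Big)\Big(1-\frac{\delta r}{1+r}\Big).
\]
Here $\psi\ge1$ on $(-1,0]$, $0<\psi\le1$ on $[0,1]$, and $\psi\ge\frac14$ on $[1,1/\delta]$. Thus $D\ge2A\delta^3f(r)$ on $[0,\alpha]$, where
\[
f(r):=0\ \text{ for }r\le-1,\qquad f(r):=r^3-r\ \text{ for }|r|\le1,\qquad f(r):=\tfrac14(r^3-r)\ \text{ for }r\ge1 .
\]
The point $s=\alpha$ corresponds to some $r\le-A<-1$, and the map $f\mapsto f-f^-$ is monotone. So it suffices to show that the first primitive of $f$ and the second primitive of $f-f^-$, taken from $r=-1$, are non--negative.

The primitive of $f$ is $\frac14(r^2-1)^2$ on $[-1,1]$ and $\frac1{16}(r^2-1)^2$ on $[1,\infty)$. The primitive $G$ of $f-f^-$ equals
\[
\tfrac14(r^2-1)^2\ \text{ on }[-1,0],\qquad\tfrac12(r^2-1)^2-\tfrac14\ \text{ on }[0,1],\qquad\tfrac1{16}(r^2-1)^2-\tfrac14\ \text{ on }[1,\infty).
\]
It is first positive, then negative, and positive again for $r>\sqrt3$. The claim therefore follows from
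\[
\int_{-1}^{\sqrt3}G=\frac2{15}+\frac4{15}+\frac1{16}\Big(\frac{4\sqrt3}5-\frac8{15}\Big)-\frac{\sqrt3}4=\frac{11-6\sqrt3}{30}>0 .\qedhere
\]
\end{proof}

The facts in the last lemma are essentially known \cite{LM,CMM,MPT,CSZ}. We include short proofs in the form in which we use them.

\begin{lemma}[The one--dimensional problem]\label{lem:1d}
We have $0<q_*^2\le4\sqrt6-8$. Moreover $\qc=q_*\sqrt\rho$ for $\rho>0$, and $\qc=\sqrt{8|\rho|}$ for $\rho\le0$. For $q>\qc$, the infimum $e(q)$ is attained by a non--constant function.
\end{lemma}

\begin{proof}
For periodic $w$ we have $q\int(w')^2\le\frac12\int(w'')^2+\frac{q^2}2\int w^2$. Hence
\begin{equation}\label{eq:coercive}
F_q[w]\ge\frac12\fint\big((w'')^2+w^4\big)-C ,
\end{equation}
with $C$ locally bounded in $q$.

For $\rho\le0$, the value of $\qc$ follows from Plancherel's identity and from testing with small multiples of $\cos(\sqrt{q/2}\,x)$. For $\rho>0$, the substitution $w=\sqrt\rho\,\tilde w(\rho^{1/4}x)$ reduces the problem to $\rho=1$. In that case the best multiple of the same cosine gives $e(q)\le1-\frac23(1+q^2/8)^2$ for $q>0$. So $q_*^2\le4\sqrt6-8$.

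To see that $q_*>0$, consider an interval of length one on which $\int(w')^2=\theta^2$ with $\theta>0$. Either $\int(w'')^2\ge\theta^2/4$, or $|w'|\ge\theta/2$ on the whole interval. In the second case $\sqrt{W(w)}\ge\dist(w,\{\pm1\})\ge\theta/16$ on at least half of it. Averaging over all such intervals gives $q_*\ge1/512$.

Let $q>\qc$. We approximate periodic functions by trigonometric polynomials and cut these at their critical points. This shows that $e(q)$ is the infimum of the mean energy over all $l>0$ and all monotone $w\in H^2(0,l)$ with $w'(0)=w'(l)=0$; conversely, such functions extend to periodic ones by even reflection. Consider a minimising sequence. Since $e(q)<\min W$, we may assume $\fint(w')^2\ge c$, and $l\ge\pi/\sqrt q$ by Poincar\'e's inequality. By \eqref{eq:coercive}, the means of $(w'')^2$, $w^4$ and $(w')^2$ are bounded. Therefore
\[
\|w'\|_\infty^2\le2\|w'\|_2\|w''\|_2\le Cl,\qquad\|w\|_\infty^3\le C+3\|w^2\|_2\|w'\|_2\le Cl .
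\]
By monotonicity, $cl\le\int(w')^2\le2\|w\|_\infty\|w'\|_\infty\le Cl^{5/6}$. So $l$ is bounded, and the direct method gives a minimiser. It is not constant, because $e(q)<\min W$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{vdBB} J. B. van den Berg and D. Blanco. Stability of patterns in variational systems with continuous symmetries: a computer-assisted approach. arXiv:2611.12826, 2026.

\bibitem{BH} D. Bonheure and F. Hamel. One-dimensional symmetry and Liouville type results for the fourth order Allen--Cahn equation in $\R^N$. arXiv:1508.00333, 2015.

\bibitem{BKM} D. Brazke, H. Kn\"upfer and A. Marciniak-Czochra. $\Gamma$-limit for a sharp interface model related to pattern formation on biomembranes. arXiv:2207.01974, 2022.

\bibitem{CDFL} M. Chermisi, G. Dal Maso, I. Fonseca and G. Leoni. Singular perturbation models in phase transitions for second-order materials. \emph{Indiana Univ. Math. J.} 60, 2011.

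\bibitem{CSZ} M. Cicalese, E. N. Spadaro and C. I. Zeppieri. Asymptotic analysis of a second-order singular perturbation model for phase transitions. \emph{Calc. Var. Partial Differential Equations} 41, 2011.

\bibitem{CMM} B. D. Coleman, M. Marcus and V. J. Mizel. On the thermodynamics of periodic phases. \emph{Arch. Ration. Mech. Anal.} 117, 1992.

\bibitem{DKR} S. Daneri, A. Kerschbaum and E. Runa. One-dimensionality of the minimizers for a diffuse interface generalized antiferromagnetic model in general dimension. arXiv:1907.06419, 2019.

\bibitem{DR19} S. Daneri and E. Runa. Exact periodic stripes for minimizers of a local/nonlocal interaction functional in general dimension. \emph{Arch. Ration. Mech. Anal.} 231, 2019.

\bibitem{DR24} S. Daneri and E. Runa. A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions. arXiv:2406.13773, 2024.

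\bibitem{FHLZ} I. Fonseca, G. Hayrapetyan, G. Leoni and B. Zwicknagl. Domain formation in membranes near the onset of instability. \emph{J. Nonlinear Sci.} 26, 2016.

\bibitem{GLL} A. Giuliani, J. L. Lebowitz and E. H. Lieb. Periodic minimizers in 1D local mean field theory. \emph{Comm. Math. Phys.} 286, 2009.

\bibitem{GS} A. Giuliani and R. Seiringer. Periodic striped ground states in Ising models with competing interactions. \emph{Comm. Math. Phys.} 347, 2016.

\bibitem{IZ} R. Ignat and H. Zorgati. Dimension reduction and optimality of the uniform state in a Phase-Field-Crystal model involving a higher order functional. arXiv:1812.09200, 2018.

\bibitem{JK} W. Jin and R. V. Kohn. Singular perturbation and the energy of folds. \emph{J. Nonlinear Sci.} 10, 2000.

\bibitem{Kato} T. Kato. Schr\"odinger operators with singular potentials. \emph{Israel J. Math.} 13, 1972.

\bibitem{KSA} S. Komura, N. Shimokawa and D. Andelman. Tension-induced morphological transition in mixed lipid bilayers. \emph{Langmuir} 22, 2006.

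\bibitem{LA} S. Leibler and D. Andelman. Ordered and curved meso-structures in membranes and amphiphilic films. \emph{J. Physique} 48, 1987.

\bibitem{LM} A. Leizarowitz and V. J. Mizel. One dimensional infinite-horizon variational problems arising in continuum mechanics. \emph{Arch. Ration. Mech. Anal.} 106, 1989.

\bibitem{MPT} V. J. Mizel, L. A. Peletier and W. C. Troy. Periodic phases in second-order materials. \emph{Arch. Ration. Mech. Anal.} 145, 1998.

\bibitem{Mod} L. Modica. The gradient theory of phase transitions and the minimal interface criterion. \emph{Arch. Ration. Mech. Anal.} 98, 1987.

\bibitem{Mor} C. B. Morrey. On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I. \emph{Amer. J. Math.} 80, 1958.

\bibitem{PT} L. A. Peletier and W. C. Troy. \emph{Spatial Patterns: Higher Order Models in Physics and Mechanics}. Birkh\"auser, 2001.

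\bibitem{Reg} D. Reggiani. Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies. arXiv:2610.08485, 2026.

\bibitem{Rei} R. C. Reilly. Applications of the Hessian operator in a Riemannian manifold. \emph{Indiana Univ. Math. J.} 26, 1977.

\bibitem{SA} M. Seul and D. Andelman. Domain shapes and patterns: the phenomenology of modulated phases. \emph{Science} 267, 1995.

\bibitem{SH} J. Swift and P. C. Hohenberg. Hydrodynamic fluctuations at the convective instability. \emph{Phys. Rev. A} 15, 1977.

\end{thebibliography}

\end{document}
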